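\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{corollary}{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem*{remark*}{\bf Remark}
\newtheorem*{conj*}{\bf Conjecture}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
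\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\inv}{inv}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{The first non-vanishing quadratic twist of an elliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G40, 11G05, 11F67, 11R29.}
\keywords{$L$-function, quadratic twist, elliptic curve, Cassels--Tate pairing, class group}

\begin{abstract}
Hoffstein and Kontorovich conjectured that an automorphic $L$-function of level $N$ has a quadratic twist of discriminant $O_\varepsilon(N^\varepsilon)$ with non-zero central value. We prove this for every elliptic curve over $\Q$ with a rational point of order two.

For an arbitrary elliptic curve of conductor $N$ we replace the convexity bound $N^{1+\varepsilon}$ by $N^{0.64}$, and we reduce the conjecture to the expected bound for $2$-torsion in class groups of cubic fields. The same bounds hold for the first twist of analytic rank one. The proof is a second descent, and it uses the recent quasi-Riemann hypothesis over number fields and the $2$-converse theorem.
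\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of results}
Let $\pi$ be a cuspidal automorphic representation of $\operatorname{GL}_2(\mathbb{A}_\Q)$ with level $N$, fixed archimedean type, and root number other than $-1$. Hoffstein and Kontorovich \cite{HK} showed that
\begin{equation}\label{nonvanish}
L(1/2,\pi\otimes\chi_d)\neq0
\end{equation}
for some fundamental discriminant with $|d|\ll_\varepsilon N^{1+\varepsilon}$. This is the convexity bound for the problem. They also made the following

\begin{conj*}
There is a fundamental discriminant $d$ satisfying \eqref{nonvanish} and $|d|\ll_\varepsilon N^{\varepsilon}$.
\end{conj*}

Moment methods have gained little over convexity, even under strong hypotheses. For the analogous problem with the central derivative, Petrow \cite{Pe} saved a power of $\log N$ under GRH. Dunn \cite{Du} obtained a power saving at certain levels with a large square factor, assuming a sub-Weyl bound for the twists and subconvexity for the symmetric square. Under the Lindel\"of hypothesis his bound is $(NN_0)^{1/2+\varepsilon}$, where $N_0$ is the squarefree part of $N$.

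This paper concerns the representation $\pi_E$ of an elliptic curve $E/\Q$ of conductor $N$. Write $E^{(d)}$ for the twist of $E$ by $d$, and put
\[
R:=2^{\omega(N)}\log N,\qquad\text{so that}\qquad R\ll_\varepsilon N^\varepsilon.
\]
If $E(\Q)[2]=0$, a point of order two generates a cubic field $K$. In this case we write
\[
D:=|\operatorname{disc}K|\qquad\text{and}\qquad h:=|\Cl(K)[2]|.
\]
One has $D\ll N$. By a theorem of Bhargava, Shankar, Taniguchi, Thorne, Tsimerman and Zhao \cite[Theorem~1.1]{BSTTTZ},
\begin{equation}\label{hbound}
h\ll_\varepsilon D^{0.2784\ldots+\varepsilon}.
\end{equation}

\begin{theorem}\label{mainthm}
There is an absolute constant $A$ with the following property. For every elliptic curve $E/\Q$ of conductor $N$ there are fundamental discriminants $d_0$ and $d_1$ such that
\[
\operatorname*{ord}_{s=1/2}L(s,\pi_E\otimes\chi_{d_j})=j\qquad(j=0,1),
\]
every prime dividing $2N$ splits in $\Q(\sqrt{d_j})$, and the following bounds hold.
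\begin{enumerate}
\item[(i)] If $E(\Q)[2]\neq0$, then $|d_j|\leq R^A\ll_\varepsilon N^\varepsilon$.
\item[(ii)] If $E(\Q)[2]=0$, then $|d_j|\leq R^Ah^8$ and $|d_j|\ll_\varepsilon N^\varepsilon(hD)^{1/2}$.
\end{enumerate}
In particular, $|d_j|\ll N^{0.64}$ for every $E$.
\end{theorem}

\begin{remark*}
~\begin{itemize}
\item No conjecture is assumed. We do rely on two theorems from 2026 that are at present preprints: the quasi-Riemann hypothesis over number fields \cite{Liu,OA1} and the $2$-converse theorem \cite{OA2}. They are stated in Section~\ref{inputs}.
\item Part (i) proves the conjecture for all curves with a rational point of order two, and so for all Frey curves. When $\omega(N)$ is bounded, the twist has size $(\log N)^{O(1)}$.
\item For the other curves we fall short of the conjecture. Part (ii) deduces it from the expected bound $h\ll_\varepsilon D^\varepsilon$ (see \cite{BS}). The mean of $h$ over cubic fields is bounded \cite{Bh}. Hence, for small $\varepsilon>0$, all but $O_\varepsilon(Y^{1-\varepsilon})$ cubic fields with $D\le Y$ have the property that $|d_j|\ll_\varepsilon N^{9\varepsilon}$ for every curve attached to them.
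\item There is no condition on the shape of $N$. For semistable curves, the methods of \cite{Du,Pe} give no power saving even under GRH.
\item Goldfeld's conjecture is now known \cite{Sm2,OA2}. It describes the twists of a fixed curve as $|d|\to\infty$, and does not locate the first non-vanishing one.
\end{itemize}
\end{remark*}

\begin{corollary}\label{cor}
The curves $E^{(d_0)}$ and $E^{(d_1)}$ have Mordell--Weil rank zero and one respectively. If $E$ has analytic rank at most one, then $E$ has a Heegner point of infinite order over an imaginary quadratic field whose discriminant obeys the bounds of Theorem~\ref{mainthm}.
\end{corollary}

Theorem~\ref{mainthm} comes from a result on Selmer groups. Let $s_2(E)$ be the $\Z_2$-corank of the $2^\infty$-Selmer group of $E$. For $1/2\le\theta<1$, let $\mathrm Z(\theta)$ be the statement that no Dedekind zeta function vanishes in $\Re s>\theta$.

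\begin{theorem}\label{selthm}
Suppose that $\mathrm Z(\theta)$ holds. For each $E/\Q$ and each choice of sign there is a fundamental discriminant $d\neq1$ of that sign such that every prime dividing $2N$ splits in $\Q(\sqrt d)$, and $s_2(E^{(d)})\le1$. If $E(\Q)[2]\ne0$ one can take $|d|\le R^{A}$, where $A=A(\theta)$. If $E(\Q)[2]=0$ one can take
\begin{equation}\label{twobounds}
|d|\ll_{\theta,\varepsilon}\min\big(R^{A}h^{1/(1-\theta)+\varepsilon},\ N^\varepsilon(hD)^{1/2}\big).
\end{equation}
\end{theorem}

Thus the value of $\theta$ affects only the constant $A$ and the exponent $8$ in Theorem~\ref{mainthm}. The extended Riemann hypothesis $\mathrm Z(1/2)$ would lower $0.64$ to $0.557$. A proof of it has been announced in \cite{ERH}, but we do not use this. By Monsky's parity theorem \cite{Mon}, one of the two twists in Theorem~\ref{selthm} has $s_2=0$. So the small twist of Mordell--Weil rank zero does not depend on the $2$-converse theorem.

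\subsection{Heuristics and outline}
Mazur and Rubin \cite{MR} shrink the $2$-Selmer group by twisting with one prime at a time. Each prime changes its dimension $r$ by at most two. As $r$ might be of order $\log N$, and of order $\log N/\log\log N$ in case (i), this is too expensive for us. Instead we leave the Selmer group essentially unchanged, and make the Cassels--Tate pairing on it as non-degenerate as parity allows.

For suitable primes $p$, twisting by $p$ changes the pairing of two classes $a,b$ by a Frobenius symbol $\psi_{a,b}(\Frob_p)$ in a field of bounded degree. This phenomenon is due to Smith \cite{Sm1}, Harpaz \cite{Ha} and Morgan \cite{Mo1,Mo2}. Prescribing the whole pairing by the Chebotarev theorem would involve a field of degree about $2^{r^2/2}$, which is again too expensive. However, an alternating form $B$ on an $\F$-vector space $W$ satisfies
\begin{equation}\label{radsum}
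|\rad B|=\frac1{|W|}\sum_{a,b\in W}(-1)^{B(a,b)},
\end{equation}
and each term on the right involves a single pair. The linearly dependent pairs contribute less than $3$. If averaging over $p$ saves a factor $|W|$ in all other terms, then some twist has $|\rad B|<4$, and so has corank at most one. A zero-free half-plane provides this saving once $p$ exceeds a power of $R|W|$.

Rational $2$-torsion creates subspaces of $W$ on which the pairing does not move. Isogenies are also the source of the exceptional cases in Smith's work \cite{Sm2}. We show that some curve in the isogeny class has these subspaces small enough for a first moment argument to succeed.

When $h$ is large, we sum over $b$ before estimating. For fixed $a$, the symbols $\psi_{a,b}$ are class group characters of a quartic field of discriminant $\pm D$, the field that appears in explicit $4$-descent \cite{MSS}. We then need an upper bound for the number of ideals of norm at most $X$ in a subgroup of index about $h$ in its class group. The functional equation relates the lengths $X$ and $D/X$, and multiplication of ideals relates $Y$ and $Y^2$. Together they give the expected upper bound for $X\ge(hD)^{1/2}$. This use of reflection and squaring is modelled on an argument of Heath-Brown \cite{HB}.

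Section~\ref{prelim} collects the tools. Section~\ref{constr} constructs the family of twists, and Section~\ref{quartic} counts ideals. The theorems are proved in Section~\ref{endgame}.

\section*{Conventions}
We fix $\theta$ such that $\mathrm Z(\theta)$ holds. Constants may depend on $\theta$ and on a small $\varepsilon>0$, but never on $E$. Dimensions are over $\F$, quadratic characters of Galois groups take values in $\F$, cochains are continuous, and $\partial$ is the coboundary.

\section{Preliminaries}\label{prelim}

\subsection{Two recent theorems}\label{inputs}

\begin{thmA}[{\cite[Main theorem]{Liu}}]
The statement $\mathrm Z(\theta)$ holds with $\theta=0.8749<7/8$.
\end{thmA}

The first zero-free half-plane, for Dirichlet $L$-functions and over $\Q(\sqrt{-3})$, was obtained by OpenAI \cite{OA1}. Cureton and Thorner extended it to all number fields with $\theta=31/32$; see the introduction of \cite{Liu}.

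\begin{thmB}[\cite{OA2}]
Let $E/\Q$ be an elliptic curve with $s_2(E)\le1$. Then the analytic rank and the Mordell--Weil rank of $E$ both equal $s_2(E)$.
\end{thmB}

Burungale and Tian \cite{BT} give a separate proof in corank zero, which covers in particular the curves with a rational point of order two.

\subsection{Primes}
Let $S$ be the set of primes dividing $2N$, and put
\[
M:=\Q\big(\sqrt{-1},\ \sqrt q:q\in S\big).
\]
This field contains every quadratic field that is unramified at the primes outside $S$. By quadratic reciprocity, a prime that splits completely in $M$ is a square in $\Q_q$ for every $q\in S$.

\begin{lemma}\label{cheb}
Let $L/\Q$ be Galois of degree $n$ and unramified at the primes outside $S$. Let $f$ be a class function on $\Gal(L/\Q)$ with $|f|\le1$ and mean $\bar f$. For $x\ge2$,
\[
\sum_{\substack{x<p\le2x\\ p\notin S}}f(\Frob_p)\log p=\bar f\,x+O\big(n^2x^\theta\log^2(nNx)\big).
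\]
\end{lemma}

\begin{proof}
Let $f$ first be the indicator function of a conjugacy class. Use the explicit formula of Lagarias and Odlyzko \cite[Theorem~7.1]{LO}, truncated at height $x$. The non-trivial zeros of $\zeta_L$ lie in $1-\theta\le\Re s\le\theta$. So their estimation under GRH applies with $x^\theta$ in place of $x^{1/2}$, and gives the error $O(x^\theta\log x\log(|\operatorname{disc}L|\,x^n))$; compare \cite{FSW}. We have $\log|\operatorname{disc}L|\le n\log(2nN)$ by \cite[Proposition~6]{Se}. Now sum over at most $n$ classes.
\end{proof}

\subsection{Selmer groups}
Let $G:=\Gal(\overline\Q/\Q)$. We write $G_F$ for the subgroup fixing a field $F$, and $G_v\supseteq I_v$ for decomposition and inertia groups. Put $V:=E[2]$, let $G_V$ be the kernel of the action of $G$ on $V$, and let $e:V\times V\to\F$ be the Weil pairing. In any basis, $e$ is the determinant. Cup products of $V$-valued cochains are formed with $e$.

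Let $\Sel(E)\subseteq H^1(G,V)$ be the $2$-Selmer group and $\delta$ the Kummer map. The local conditions $\delta(E(\Q_v))$ are isotropic for the cup product. At $p\notin S$ the local condition consists of the unramified classes, so a cocycle representing a Selmer class vanishes on $I_p$.

A class $a\in H^1(G,V)$ restricts to a $G$-equivariant homomorphism $G_V\to V$. \emph{This homomorphism determines $a$.} Indeed, $V$ is free over the group ring of a Sylow $2$-subgroup of $G/G_V$, so $H^1(G/G_V,V)=0$.

The Cassels--Tate pairing induces an alternating form $\langle\ ,\ \rangle_E$ on $\Sel(E)$ with values in $\F=\frac12\Z/\Z$ \cite{Ca1}. Its radical contains the preimage of the maximal divisible subgroup of $\Sha(E)$. Hence
\begin{equation}\label{radcorank}
\delta(E(\Q))\subseteq\rad\langle\ ,\ \rangle_E\qquad\text{and}\qquad
\dim\rad\langle\ ,\ \rangle_E\ge s_2(E)+\dim V^G.
\end{equation}

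We recall its definition \cite[Section~12.2]{PS}. Let $a,b$ be cocycles representing Selmer classes. Choose a cochain $\tilde a$ with values in $E[4]$ and $2\tilde a=a$. Identifying $\F$ with $\{\pm1\}$ and using $H^3(G,\overline\Q^\times)=0$, we can write $\partial\tilde a\cup b=\partial\xi$. For each place $v$ choose a cocycle $\tilde a_v:G_v\to E[4]$ with $2\tilde a_v=a|_{G_v}$ whose class comes from $E(\Q_v)$. In additive notation,
\begin{equation}\label{ctdef}
\langle a,b\rangle_E=\sum_v\inv_v\big((\tilde a-\tilde a_v)\cup b-\xi\big).
\end{equation}

The following bounds are standard; compare \cite{BK}.

\begin{lemma}\label{size}
If $V^G\ne0$, then $|\Sel(E)|\le4^{|S|+1}$. If $V^G=0$, let $W_0\subseteq\Sel(E)$ consist of the classes that are locally trivial at every place of $S\cup\{\infty\}$. Then
\[
[\Sel(E):W_0]\le4^{|S|+1},\qquad|W_0|\le h,\qquad D\ll N.
\]
\end{lemma}

\begin{proof}
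If $V^G\neq0$, then $V$ is an extension of $\F$ by $\F$, and there are $2^{|S|+1}$ quadratic characters unramified outside $S$.

Suppose that $V^G=0$. The index of $W_0$ is at most $\prod_{v\in S\cup\{\infty\}}|E(\Q_v)/2E(\Q_v)|\le4^{|S|+1}$. The module $V$ is a direct summand of $\operatorname{Ind}_{G_K}^G\F$. So Shapiro's lemma embeds $W_0$ in the group of everywhere unramified quadratic characters of $K$. Finally, $v_p(D)=2-\dim V^{I_p}\le v_p(N)$ for $p\ge5$, and $v_p(D)\le5$ for $p=2,3$.
\end{proof}

\subsection{Random alternating forms}
Let $W$ be a finite $\F$-vector space with subspaces $W_1,\dots,W_k$ that pairwise intersect in zero, where $0\le k\le3$. Call $(a,b)\in W^2$ \emph{generic} if $a,b$ are linearly independent and no $W_i$ contains both.

\begin{lemma}\label{forms}
Let $B$ be a random alternating form on $W$. Suppose that each restriction $B|_{W_i}$ is a fixed form, whose radical $U_i$ satisfies
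\begin{equation}\label{balanced}
\dim W_i+\dim U_i\le\dim W.
\end{equation}
Put $\alpha(a,b):=|\Ex\,(-1)^{B(a,b)}|$. Then $\dim\rad B\le1$ with positive probability under either of the following conditions:
\begin{enumerate}
\item[(i)] $k=0$ and $\sum_{(a,b)\ \mathrm{generic}}\alpha(a,b)\le|W|$;
\item[(ii)] $\alpha(a,b)\le\frac14|W|^{-2}$ for all generic $(a,b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are $3|W|-2$ linearly dependent pairs, and $B$ vanishes on them. The sum of $(-1)^{B(a,b)}$ over $W_i^2$ is $|W_i||U_i|$, so the sum over the independent pairs in $W_i^2$ is smaller. By \eqref{radsum},
\begin{equation}\label{firstmoment}
\Ex\,|\rad B|<3+\sum_{i=1}^k\frac{|W_i||U_i|}{|W|}+\frac1{|W|}\sum_{(a,b)\ \mathrm{generic}}\alpha(a,b).
\end{equation}
Under (i) this gives $\Ex\,|\rad B|<4$, as required.

Assume (ii), so that the last term of \eqref{firstmoment} is at most $1/4$. Note that $\dim W_i+\dim U_i$ is even and $\dim\rad B\equiv\dim W\pmod2$. If $\dim W$ is odd, each ratio $|W_i||U_i|/|W|$ is at most $1/2$. Then $\Ex\,|\rad B|<8$, which suffices by parity. If $\dim W$ is even and all the inequalities \eqref{balanced} are strict, each ratio is at most $1/4$, and $\Ex\,|\rad B|<4$.

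It remains to treat equality in \eqref{balanced}, say for $i=1$. Then $B$ induces a pairing $U_1\times W/W_1\to\F$ between spaces of the same size $u$. If $0\ne a\in U_1$ and $b\notin W_1$, then $(a,b)$ is generic. So the expected size of the left kernel is
\[
\frac1u\sum_{a\in U_1}\sum_{b\in W/W_1}\Ex\,(-1)^{B(a,b)}\le1+(u-1)\Big(\frac1u+\frac1{4u^2}\Big)<2.
\]
Hence the pairing is perfect with positive probability. In that event, let $x\in\rad B$. As $x$ is orthogonal to $U_1$, it lies in $W_1$. Therefore it lies in $U_1$ and in the left kernel, so $x=0$.
\end{proof}

\section{Construction of the family of twists}\label{constr}

\subsection{The governing symbol}
Let $a,b$ be cocycles representing classes in $\Sel(E)$. The class of $a\cup b$ in the Brauer group of $\Q$ is locally trivial, hence trivial. So there is a cochain $\gamma=\gamma_{a,b}:G\to\F$ with $\partial\gamma=a\cup b$, that is,
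\begin{equation}\label{gamma}
\gamma(\sigma\tau)=\gamma(\sigma)+\gamma(\tau)+e\big(a(\sigma),\sigma b(\tau)\big).
\end{equation}
By \eqref{gamma} and the cocycle relations, the formula
\[
\rho_{a,b}(\sigma)(z,y,t):=\big(z+e(a(\sigma),\sigma y)+t\gamma(\sigma),\ \sigma y+tb(\sigma),\ t\big)
\]
defines a representation of $G$ on $\F\oplus V\oplus\F$.

Let $\Omega_{a,b}$ be the set of $\sigma\in G$ with $a(\sigma),b(\sigma)\in(\sigma+1)V$. These are the elements with a fixed point in both affine actions $y\mapsto\sigma y+a(\sigma)$ and $y\mapsto\sigma y+b(\sigma)$, so $\Omega_{a,b}$ is stable under conjugation. For $\sigma\in\Omega_{a,b}$ put
\[
\psi_{a,b}(\sigma):=\gamma(\sigma)+e\big(x,b(\sigma)\big),\qquad\text{where}\quad(\sigma+1)x=a(\sigma).
\]

\begin{lemma}\label{symbol}
The function $\psi=\psi_{a,b}$ has the following properties.
\begin{enumerate}
\item[(i)] It is independent of the choice of $x$, and invariant under conjugation.
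\item[(ii)] If $a$ and $b$ are locally trivial at a prime $p$, then $\psi|_{G_p}$ is a character.
\item[(iii)] One can choose $\gamma$ so that $\psi$ vanishes on $I_p$ for all $p\notin S$, and for all $p\in S$ at which $a$ and $b$ are locally trivial. Then $\rho_{a,b}$ is unramified outside $S$.
\item[(iv)] If $\sigma\in\Omega_{a,b}$ and $\tau\in G_V$, then $\sigma\tau^2\in\Omega_{a,b}$ and $\psi(\sigma\tau^2)=\psi(\sigma)+e(a(\tau),b(\tau))$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $(\sigma+1)y=b(\sigma)$, then
\[
e(a(\sigma),\sigma y)=e(\sigma x+x,\sigma y)=e(x,y+\sigma y)=e(x,b(\sigma)).
\]
So $\psi(\sigma)=0$ exactly when $\rho_{a,b}(\sigma)$ fixes a vector with $t=1$. This proves (i).

For (ii), write $a|_{G_p}=\partial x$. Then $\psi=\gamma+x\cup b$ on $G_p$, and this cochain has zero coboundary.

For $p\notin S$, the cocycles $a,b$ vanish on $I_p$. So $\psi=\gamma$ is a quadratic character of $I_p$, and it is trivial for almost all $p$. Together with (ii), this shows that for each prime $p$ in (iii), $\psi|_{I_p}$ is the restriction of a quadratic character of $G$ ramified at no other prime. Adding these characters to $\gamma$ proves (iii).

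In (iv), $\tau^2$ acts trivially on $V$ and $a(\tau^2)=b(\tau^2)=0$. By \eqref{gamma} we have $\gamma(\sigma\tau^2)=\gamma(\sigma)+\gamma(\tau^2)$ and $\gamma(\tau^2)=e(a(\tau),b(\tau))$.
\end{proof}

From now on $\gamma$ is chosen as in (iii). The next lemma tells us when (iv) can be used to change the value of $\psi$.

\begin{lemma}\label{degenerate}
Let $a,b\in H^1(G,V)$ be linearly independent, and suppose that $e(a(\tau),b(\tau))=0$ for all $\tau\in G_V$. Then some $G$-stable line $\ell\subset V$ contains $a(G_V)$ and $b(G_V)$.
\end{lemma}

\begin{proof}
The matrices with columns $a(\tau),b(\tau)$, for $\tau\in G_V$, form a linear space of singular $2\times2$ matrices. They have no common non-zero kernel vector, because a class is determined by its restriction to $G_V$. So two non-zero members $m_1,m_2$ have different kernels.

Two matrices of rank one with different kernels and different images have an invertible sum. Hence $m_1$ and $m_2$ have the same image $\ell$. The kernel of any other non-zero member differs from that of $m_1$ or that of $m_2$, so its image is also $\ell$. Finally, $\ell=a(G_V)$ is $G$-stable.
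\end{proof}

\subsection{Variation of the pairing}
Versions of the following formula appear in \cite{Sm1,Ha,Mo1,Mo2}. We give a proof that is valid for every Galois action on $V$.

\begin{prop}\label{variation}
Let $d$ be a product of distinct primes that split completely in $M$. Let $a,b\in\Sel(E)$ be locally trivial at every $p\mid d$. Then $a,b\in\Sel(E^{(d)})$, and
\[
\langle a,b\rangle_{E^{(d)}}=\langle a,b\rangle_E+\sum_{p\mid d}\psi_{a,b}(\Frob_p).
\]
\end{prop}

\begin{proof}
Let $\chi:G\to\F$ be the character of $\Q(\sqrt d)$. It vanishes on $G_v$ for $v\in S\cup\{\infty\}$. So $E$ and $E^{(d)}$ have the same local conditions at all places $v\nmid d$, and the first claim follows.

Identify $E^{(d)}[4]$ with $E[4]$, on which $\sigma$ now acts by $y\mapsto\sigma y+2\chi(\sigma)\sigma y$. Write $\partial'$ for the corresponding coboundary. Then $\partial'\tilde a=\partial\tilde a+\chi\cup a$, and so
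\[
\partial'\tilde a\cup b=\partial(\xi+\chi\cup\gamma).
\]
Let $\tilde a'_v$ be the local lifts for $E^{(d)}$. By \eqref{ctdef}, the two pairings differ by $\sum_v\inv_v(c_v)$, where
\[
c_v:=(\tilde a'_v-\tilde a_v)\cup b+\chi\cup\gamma.
\]

For $v\in S\cup\{\infty\}$ take $\tilde a'_v=\tilde a_v$, so that $c_v=0$. For a prime $v\nmid2Nd$, every cochain in $c_v$ factors through $G_v/I_v\cong\widehat\Z$. As $H^2(\widehat\Z,\F)=0$, we get $\inv_v(c_v)=0$.

For $p\mid d$ write $a|_{G_p}=\partial x$, and choose $\tilde x\in E[4]$ with $2\tilde x=x$. We may take $\tilde a_p=\partial\tilde x$ and $\tilde a'_p=\partial'\tilde x=\partial\tilde x+\chi\cup x$. Then
\[
c_p=\chi\cup(x\cup b+\gamma)=\chi\cup\psi_{a,b}.
\]
Here $\psi_{a,b}$ is an unramified character of $G_p$ and $v_p(d)=1$. Hence $\inv_p(c_p)=\psi_{a,b}(\Frob_p)$.
\end{proof}

\subsection{Choice of a curve in the isogeny class}
Suppose that $V^G\ne0$, and put $t(E):=2-\dim V^G\in\{0,1\}$. For a $G$-stable line $\ell\subset V$, let
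\[
W_\ell:=\ker\big(\Sel(E)\to H^1(G,V/\ell)\big),
\]
and let $U_\ell$ be the radical of the restriction of $\langle\ ,\ \rangle_E$ to $W_\ell$.

\begin{lemma}\label{sink}
After replacing $E$ by an isogenous curve with a rational point of order two, we have
\begin{equation}\label{sinkeq}
\dim W_\ell+\dim U_\ell\le\dim\Sel(E)-t(E)
\end{equation}
for every $G$-stable line $\ell\subset V$.
\end{lemma}

\begin{proof}
Let $\phi:E\to E'$ be the isogeny with kernel $\ell$. Its dual $\hat\phi$ has kernel $\ell':=\phi(V)$. Define $W_{\ell'},U_{\ell'}\subseteq\Sel(E')$ as above. The map
\[
\phi_*:\Sel(E)\to\Sel_{\hat\phi}(E')\subseteq H^1(G,\ell')
\]
has kernel $W_\ell$. Cassels \cite[Theorem~1.2]{Ca2} proved that a class of $\Sha(E')$ lies in $\phi\Sha(E)$ exactly when it is orthogonal to $\Sha(E')[\hat\phi]$. Since $E(\Q)/2E(\Q)$ maps onto $E(\Q)/\hat\phi E'(\Q)$, it follows that the image of $\phi_*$ is the radical of the Cassels--Tate pairing on $\Sel_{\hat\phi}(E')$.

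This pairing is pulled back along the surjection $\Sel_{\hat\phi}(E')\to W_{\ell'}$. The kernel of that surjection is the kernel of $H^1(G,\ell')\to H^1(G,E'[2])$, which has dimension $t(E')$. Therefore
\[
\dim\Sel(E)-\dim W_\ell=\dim U_{\ell'}+t(E').
\]
So \eqref{sinkeq} is equivalent to
\[
\dim U_\ell+t(E)\le\dim U_{\ell'}+t(E').
\]
In particular, if \eqref{sinkeq} fails for $(E,\ell)$, then it holds for $(E',\ell')$.

Whenever \eqref{sinkeq} fails for some $\ell$, move from $E$ to $E'$. No step reverses the previous one, so any composite of consecutive steps has non-trivial cyclic kernel. An endomorphism defined over $\Q$ is an integer, so no curve is visited twice. The isogeny class is finite, and hence the process stops.
\end{proof}

\subsection{The twisting primes}
Isogenies preserve $N$ and the coranks $s_2(E^{(d)})$. So if $V^G\ne0$ we assume \eqref{sinkeq} from now on. Note that $G_M\subseteq G_V$ in that case. We define a subspace $W\subseteq\Sel(E)$ and a set $\Sigma\subseteq G_M$.

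\begin{enumerate}
\item[(I)] If $V^G=0$, let $W:=\Sel(E)$. Let $\Sigma$ consist of the elements of $G_M$ that have order three on $V$. It contains the square of any element of $G$ that has order three on $V$.
\item[(II)] If $V^G=V$, let $W:=\Sel(E)$ and $\Sigma:=G_M$. Every Selmer class vanishes on $\Sigma$.
\item[(III)] If $V^G=\ell$ is a line, write $\bar a:G\to V/\ell$ for the character induced by $a$. By \eqref{sinkeq}, some $a_1\in\Sel(E)$ has $\bar a_1\ne0$. A group is not a union of two proper subgroups, so there is $\tau_0\notin G_V$ with $\bar a_1(\tau_0)\neq0$. Let
\[
W:=\{a\in\Sel(E):\bar a(\tau_0)=0\},
\]
and let $\Sigma$ consist of the $\sigma\in G_M$ with $a(\sigma)=a(\tau_0^2)$ for all $a\in\Sel(E)$.
\end{enumerate}

In case (III) we have $a(\tau_0^2)=(1+\tau_0)a(\tau_0)$, and $1+\tau_0$ induces an isomorphism $V/\ell\to\ell$. Hence in both cases (II) and (III), for every $\sigma\in\Sigma$,
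\begin{equation}\label{evaluation}
\text{the map } \Sel(E)\to V,\ a\mapsto a(\sigma),\ \text{has kernel } W \text{ and image } (V^G)^\perp.
\end{equation}
In these two cases $W$ contains every $W_\ell$, and $\dim W=\dim\Sel(E)-t(E)$. Distinct $W_\ell$ intersect in zero. By \eqref{sinkeq}, the subspaces $W_\ell$ satisfy \eqref{balanced}. The word \emph{generic} will refer to these subspaces; in case (I) there are none.

In all three cases $\Sigma$ is non-empty and stable under conjugation. For (III) this uses $a(g\sigma g^{-1})=g\,a(\sigma)$ and $a(\sigma)\in V^G$. We also have $\Sigma\subseteq\Omega_{a,b}$ for $a,b\in W$, and
\begin{equation}\label{stable}
\Sigma\tau^2=\Sigma\qquad\text{for all }\tau\in G_V.
\end{equation}
Finally, $\Sigma$ is a union of cosets of $G_{L_0}$ for a Galois field $L_0$ of degree $R^{O(1)}$ that is unramified outside $S$. In case (I) take $L_0=M\,\Q(E[2])$. Otherwise take the extension of $M$ cut out by all the Selmer classes, and use Lemma~\ref{size}.

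Let $\cP$ be the set of primes $p\notin S$ with $\Frob_p\in\Sigma$. Call $d>1$ \emph{admissible} if $d\in\cP$, or if we are in case (I) and $d$ is a product of distinct primes of $\cP$. An admissible $d$ is a fundamental discriminant, and every prime of $S$ splits in $\Q(\sqrt d)$.

The classes of $W$ are locally trivial at each $p\in\cP$. So Proposition~\ref{variation} gives $W\subseteq\Sel(E^{(d)})$ for admissible $d$. Let $B_d$ be the restriction of $\langle\ ,\ \rangle_{E^{(d)}}$ to $W$, and $B_1$ that of $\langle\ ,\ \rangle_E$. Then
\begin{equation}\label{Bd}
B_d=B_1+\sum_{p\mid d}\Psi_p,\qquad\text{where}\quad\Psi_p(a,b):=\psi_{a,b}(\Frob_p).
\end{equation}
In particular $\Psi_p=B_1+B_p$ is an alternating form, independent of the choices of cocycles and of $\gamma$.

\begin{prop}\label{family}
For admissible $d$ we have $s_2(E^{(d)})\le\dim\rad B_d$. Moreover, $B_d$ and $B_1$ agree on each $W_\ell$.
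\end{prop}

\begin{proof}
Let $\delta'$ be the Kummer map of $E^{(d)}$. We claim that $\delta'$ is injective on $V^G=E^{(d)}(\Q)[2]$, and that
\begin{equation}\label{twistsel}
\Sel(E^{(d)})=W\oplus\delta'(V^G).
\end{equation}
The first assertion then follows from \eqref{radcorank}.

In case (I), $H^1(G_p,V)=0$ for $p\mid d$. The two curves have the same local conditions everywhere, and \eqref{twistsel} holds.

In the other cases $d=p$, and $G_p$ acts trivially on $V$. A generator $\iota$ of tame inertia at $p$ acts on $E^{(p)}[4]$ as $-1$. So $\delta'(x)(\iota)=x$ for $x\in V=E^{(p)}(\Q_p)[2]$. The local condition of $E^{(p)}$ at $p$ has order four, so evaluation at $\iota$ maps it isomorphically onto $V$. This proves that $\delta'$ is injective on $V^G$ and that the sum in \eqref{twistsel} is direct.

Let $c\in\Sel(E^{(p)})$ and $x:=c(\iota)$. For $a\in\Sel(E)$, the class $c\cup a$ is locally trivial away from $p$. By reciprocity,
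\[
0=\inv_p(c\cup a)=e\big(x,a(\Frob_p)\big).
\]
By \eqref{evaluation} we get $x\in V^G$. The class $c+\delta'(x)\in\Sel(E^{(p)})$ vanishes on $\iota$, so it is locally trivial at $p$. Hence it lies in $\Sel(E)$, and by \eqref{evaluation} it lies in $W$. This proves \eqref{twistsel}.

Classes $a,b\in W_\ell$ are represented by cocycles with values in $\ell$. Then $a\cup b=0$, so $\gamma$ is a quadratic character unramified outside $S$, and it vanishes on $G_M$. Since $b$ vanishes on $\Sigma$, we get $\Psi_p(a,b)=0$.
\end{proof}

Give $\cP(x):=\cP\cap(x,2x]$ the probability measure with weights proportional to $\log p$. For $a,b\in W$ put
\[
\beta_x(a,b):=\Ex_{p\in\cP(x)}(-1)^{\Psi_p(a,b)}.
\]

\begin{lemma}\label{bias}
There is a constant $C=C(\theta)$ such that the following holds for $x\ge R^C$. The set $\cP(x)$ is non-empty, each of its elements has probability at most $R^Cx^{-1}\log x$, and
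\[
|\beta_x(a,b)|\le R^Cx^{\theta-1}\log^2x\qquad\text{for all generic }(a,b).
\]
\end{lemma}

\begin{proof}
Lemma~\ref{cheb} for $L_0$ gives $\sum_{p\in\cP(x)}\log p\ge x/(2[L_0:\Q])$ when $C$ is large. This proves the first two claims.

Let $(a,b)$ be generic. We claim that $e(a(\tau),b(\tau))=1$ for some $\tau\in G_V$. If not, Lemma~\ref{degenerate} gives a $G$-stable line $\ell$ containing $a(G_V)$ and $b(G_V)$. In case (I) there is no such line. In case (II) we get $a,b\in W_\ell$. In case (III) the characters $\bar a,\bar b$ vanish on $G_V$ and on $\tau_0$, hence on $G$, and again $a,b\in W_\ell$. Each outcome is a contradiction.

Let $f$ equal $(-1)^{\psi_{a,b}}$ on $\Sigma$ and zero elsewhere. By \eqref{stable} and Lemma~\ref{symbol}(iv), $f(\sigma\tau^2)=-f(\sigma)$ for all $\sigma\in G$. So $f$ has mean zero. It is a class function for the compositum of $L_0$ and the field cut out by $\rho_{a,b}$. This compositum has degree $R^{O(1)}$ and is unramified outside $S$, so Lemma~\ref{cheb} completes the proof.
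\end{proof}

\section{Ideals in quartic fields}\label{quartic}

\subsection{Reflection and squaring}

\begin{prop}\label{count}
Let $F$ be a quartic field with $|\operatorname{disc}F|=D$. Let $\mathcal X$ be a group of quadratic characters of its narrow class group, of order $m\le D^{1/3}$. Let $T(X)$ be the number of integral ideals of norm at most $X$ on which every character of $\mathcal X$ is trivial. Then
\[
T(X)\ll_\varepsilon D^\varepsilon\,\frac Xm\qquad\text{for all}\quad X\ge X_0:=(mD)^{1/2}.
\]
\end{prop}

\begin{proof}
Replace $\mathcal X$ by the subgroup of characters that are also unramified at infinity. This does not decrease $T(X)$, and now $|\mathcal X|\ge m/16$. Let $\mathcal N$ be the set of integral ideals in the common kernel of $\mathcal X$, and put
\[
Z(s):=\sum_{\fn\in\mathcal N}\frac1{\Nm\fn^{s}}=\frac1{|\mathcal X|}\sum_{\chi\in\mathcal X}L(s,\chi).
\]
Each $L(s,\chi)$ has root number one, and has the same conductor $D$ and gamma factor $\Gamma_F(s)$ as $\zeta_F(s)$. Hence
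\[
Z(s)=D^{1/2-s}\,\frac{\Gamma_F(1-s)}{\Gamma_F(s)}\,Z(1-s).
\]
The only pole of $Z$ is at $s=1$, with residue $O(D^\varepsilon/m)$. Also $Z(0)=0$, since $\Gamma_F$ has a pole of order at least two at $s=0$.

Fix a smooth function $u\ge0$ on $[0,\infty)$ that equals $1$ on $[0,1]$ and vanishes beyond $2$. Its Mellin transform $\widehat u$ decays rapidly in vertical strips, and its only pole is a simple one at $s=0$. Mellin inversion and the functional equation give
\[
T(X)\le\sum_{\fn\in\mathcal N}u\Big(\frac{\Nm\fn}X\Big)=\widehat u(1)X\operatorname*{Res}_{s=1}Z(s)+\frac X{\sqrt D}\sum_{\fn\in\mathcal N}u^*\Big(\frac{X\,\Nm\fn}D\Big),
\]
where
\[
u^*(y):=\frac1{2\pi i}\int_{(2)}\widehat u(1-s)\frac{\Gamma_F(s)}{\Gamma_F(1-s)}\,y^{-s}\,ds.
\]
The integrand is holomorphic for $\Re s>0$, so $u^*(y)\ll\min(y^{-\varepsilon},y^{-2})$.

Put $\Phi:=\sup_{X\ge X_0}T(X)/X$, which is finite, and $Y_0:=D/X_0=(D/m)^{1/2}$. For $X\ge X_0$ we have $X/D\ge1/Y_0$. A dyadic decomposition therefore yields
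\begin{equation}\label{reflect}
\Phi\ll\frac{D^\varepsilon}m+\frac{D^\varepsilon}{\sqrt D}\sum_{j\ge0}4^{-j}\,T(2^jY_0).
\end{equation}

The set $\mathcal N$ is closed under multiplication. An ideal $\fn$ has $O(\Nm\fn^\varepsilon)$ divisors, uniformly over quartic fields. The hypothesis $m\le D^{1/3}$ says that $Y_0^2\ge X_0$. So for $Y\ge Y_0$,
\[
T(Y)^2\ll Y^{2\varepsilon}\,T(Y^2)\le Y^{2+2\varepsilon}\,\Phi.
\]
Inserting this in \eqref{reflect} gives $\Phi\ll D^{2\varepsilon}(m^{-1}+m^{-1/2}\Phi^{1/2})$. Hence $\Phi\ll D^{4\varepsilon}/m$.
\end{proof}

\subsection{Moments of the symbols}

\begin{prop}\label{moments}
Suppose that we are in case \emph{(I)}. If $k\ge1$, $x\ge R^C$ and $x^{2k}\ge(hD)^{1/2}$, then
\[
\sum_{a,b\in W}\beta_x(a,b)^{2k}\ll_{k,\varepsilon}(Nx)^\varepsilon|W|.
\]
\end{prop}

\begin{proof}
Choose $p_1,\dots,p_{2k}$ independently from $\cP(x)$, and put $\Psi:=\Psi_{p_1}+\dots+\Psi_{p_{2k}}$. By \eqref{radsum}, the sum to be estimated equals $|W|\,\Ex\,|\rad\Psi|$. With $W_0$ as in Lemma~\ref{size}, we have $|\rad\Psi|\le4^{|S|+1}|W_0\cap\rad\Psi|$. So it is enough to prove that, for each non-zero $a\in W_0$,
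\begin{equation}\label{target}
\mathbb P\big(\Psi(a,b)=0\text{ for all }b\in W_0\big)\ll_{k,\varepsilon}\frac{(Nx)^\varepsilon}{|W_0|}.
\end{equation}

\emph{The field.} Fix a cocycle $a$, and let $V_a$ denote the set $V$ with the action $y\mapsto\sigma y+a(\sigma)$. Since $V$ is irreducible and $a\neq0$, we have $a(G_V)=V$. So this action is transitive, and the stabiliser $\{\sigma:a(\sigma)=0\}$ of $0$ is $G_F$ for a quartic field $F$. On every inertia group $a$ is a coboundary, so $V_a\cong V$ as a set with an action of that group. The $G$-set $V$ corresponds to the algebra $\Q\times K$. Hence $|\operatorname{disc}F|=D$.

\emph{The characters.} For $b\in W_0$, let $\chi_b$ be the restriction of $\gamma_{a,b}$ to $G_F$. It is a character by \eqref{gamma}, and it agrees with $\psi_{a,b}$ on $G_F\cap\Omega_{a,b}$. By Lemma~\ref{symbol}(i) and (iii), $\psi_{a,b}$ vanishes on every inertia group at a finite prime. So $\chi_b$ is a character of the narrow class group of $F$.

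For $\tau\in G_V\cap G_F$ and $g\in G_V$, the relation \eqref{gamma} gives
\[
\chi_b(g\tau g^{-1})+\chi_b(\tau)=e\big(a(g),b(\tau)\big).
\]
As $a(G_V)=V$, the character $\chi_b$ determines $b$ on $G_V\cap G_F$, which is the kernel of $a|_{G_V}$. So if $\chi_b=\chi_{b'}$, then $b+b'=\lambda\circ a$ on $G_V$ for some $\lambda\in\operatorname{End}_G(V)$. There are at most four such $\lambda$. Thus the $\chi_b$ generate an elementary abelian $2$-group of order at least $|W_0|/4$. By \eqref{hbound} we have $|W_0|\le h\ll D^{1/3}$. We may therefore choose a subgroup $\mathcal X$ whose order $m$ satisfies
\[
|W_0|\ll m\le\min(h,D^{1/3}).
\]

\emph{The count.} An element of $\Sigma$ has exactly one fixed point on $V_a$. So above each $p\in\cP$ there is a unique prime $\fp$ of $F$ of norm $p$. Its Frobenius element is a conjugate of $\Frob_p$ that lies in $G_F$, and hence $\chi_b(\fp)=\Psi_p(a,b)$.

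On the event in \eqref{target}, every $\chi_b$ is trivial on the ideal $\fp_1\cdots\fp_{2k}$. This ideal has norm at most $(2x)^{2k}$, and it determines $p_1,\dots,p_{2k}$ up to order. By Lemma~\ref{bias}, the probability of the event is at most
\[
(2k)!\,\Big(\frac{R^C\log x}x\Big)^{2k}\,T\big((2x)^{2k}\big).
\]
Since $(2x)^{2k}\ge(mD)^{1/2}$, Proposition~\ref{count} applies. Together with $D\ll N$ and $R\ll N^\varepsilon$, it gives \eqref{target}.
\end{proof}

\section{Endgame}\label{endgame}

\begin{proof}[Proof of Theorem \ref{selthm}]
We first find a positive $d$. By Proposition~\ref{family}, it suffices to find a small admissible $d$ with $\dim\rad B_d\le1$.

\emph{Rational $2$-torsion.} In cases (II) and (III) we have $|W|\le R^{O(1)}$ by Lemma~\ref{size}. Let $x$ be a large fixed power of $R$. Then Lemma~\ref{bias} gives $|\beta_x(a,b)|\le\frac14|W|^{-2}$ for all generic pairs. Consider the random form $B_p$ with $p\in\cP(x)$. By Proposition~\ref{family} and \eqref{sinkeq}, its restrictions to the $W_\ell$ are fixed and satisfy \eqref{balanced}. By \eqref{Bd}, we have $\alpha(a,b)=|\beta_x(a,b)|$. So Lemma~\ref{forms}(ii) provides a prime $d=p\le2x$.

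\emph{The first bound in \eqref{twobounds}.} In case (I) we have $|W|\le R^{O(1)}h$. By Lemma~\ref{bias} there is
\[
x\ll R^{O(1)}h^{1/(1-\theta)+\varepsilon}
\]
with $x\ge R^C$ and $|\beta_x(a,b)|\le|W|^{-1}$ for all generic pairs. Lemma~\ref{forms}(i) provides a prime $d=p\le2x$.

\emph{The second bound in \eqref{twobounds}.} Fix a small $\eta>0$. By the first bound, we may assume that $N$ is large in terms of $\eta$. Put $x:=N^\eta$, so that $x\ge R^C$. Let $k\ge1$ be minimal with $x^{2k}\ge(hD)^{1/2}$. Then $k\ll1/\eta$.

Choose $p_1,\dots,p_{2k+1}$ independently from $\cP(x)$, and let $d$ be the squarefree part of their product. The number of factors is odd, so $d>1$, and $d$ is admissible. Repeated primes cancel in pairs, so \eqref{Bd} gives $B_d=B_1+\sum_i\Psi_{p_i}$. Thus for the random form $B_d$ we have $\alpha(a,b)=|\beta_x(a,b)|^{2k+1}$. We estimate one factor by Lemma~\ref{bias} and the other $2k$ by Proposition~\ref{moments}. This gives
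\[
\sum_{(a,b)\ \mathrm{generic}}\alpha(a,b)\ll_{\eta,\varepsilon}N^{\varepsilon-\eta(1-\theta)}|W|.
\]
Take $\varepsilon=\eta(1-\theta)/2$. For large $N$ the sum is at most $|W|$, and Lemma~\ref{forms}(i) provides a suitable
\[
d\le(2x)^{2k+1}\ll_\eta N^{3\eta}(hD)^{1/2}.
\]
As $\eta$ is arbitrary, this is the second bound.

\emph{Negative discriminants.} By Lemma~\ref{cheb} there is a prime $q\notin S$ with $q\le R^{O(1)}$ whose Frobenius in $M$ is complex conjugation. By quadratic reciprocity, $-q$ is a square in $\Q_p$ for all $p\in S$. The curve $E^{(-q)}$ has conductor $Nq^2$ and the same $2$-torsion module as $E$, and its parameter $R$ is $O(2^{\omega(N)}\log N)$. Apply the positive case to $E^{(-q)}$ to obtain $d'$, which is coprime to $2Nq$. Then $d=-qd'$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm} and Corollary \ref{cor}]
By Theorem A we may take $\theta=0.8749$, so that $1/(1-\theta)<8$. Let $d_+>0$ and $d_-<0$ be given by Theorem~\ref{selthm}. Since $R>4$, they satisfy the bounds in (i) and (ii) once $A$ is large enough. By Theorem B, each of the two twists has analytic rank at most one, equal to its Mordell--Weil rank.

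Every prime dividing $N$ splits in $\Q(\sqrt{d_\pm})$. The root numbers of the twists are therefore
\[
\varepsilon(\pi_E\otimes\chi_{d_\pm})=\varepsilon(\pi_E)\,\chi_{d_\pm}(-N)=\pm\,\varepsilon(\pi_E).
\]
So one twist has analytic rank zero and the other has analytic rank one. We call their discriminants $d_0$ and $d_1$. By \eqref{hbound} and Lemma~\ref{size} we have $(hD)^{1/2}\ll N^{0.6393}$, and hence $|d_j|\ll N^{0.64}$.

Finally, suppose that $E$ has analytic rank at most one. As $E$ and $E^{(d_-)}$ have opposite root numbers, the $L$-function of $E$ over $\Q(\sqrt{d_-})$ has a simple central zero. This field has odd discriminant and satisfies the Heegner hypothesis. By the Gross--Zagier formula \cite{GZ}, its Heegner point has infinite order.
\end{proof}

\end{document}
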